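\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\title{The phase diagram of the random field Potts model with many states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the phase diagram of the nearest-neighbor Potts model in a Gaussian random field in dimension $d\geq3$, at all temperatures and all disorder strengths, when the number $q$ of states is large. A single curve separates long range order from exponential decay of the boundary influence, and long range order is monotone in the disorder strength. The transition is of first order at every point of the curve. This includes the transition of the ground state, which occurs at disorder strength $(1+o(1))d/\sqrt{2\log q}$. The proof starts from the Peierls argument of Ding--Zhuang (2021). No symmetry relates the ordered and the disordered phase, and we replace it by conditional expectations of free energies together with an inductive construction of auxiliary contour models.
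\end{abstract}

\section{Introduction}

Fix $d\geq3$. Write $o$ for the origin of $\Z^d$ and $\Lambda_N=[-N,N]^d\cap\Z^d$. For a finite set $A$, let $E(A)$ be the set of nearest-neighbor edges within $A$, and let $\partial A$ be the set of edges $(u,v)$ with $u\in A$ and $v\notin A$. The vertices carry independent standard Gaussian vectors $h_v=(h_{1,v},\dots,h_{q,v})$, with law $\P$ and expectation $\E$. Given $\epsilon\geq0$ and a boundary condition $\tau\in\{0,1,\dots,q\}^{\Z^d}$, the random field Potts model (RFPM) has Hamiltonian
\begin{equation}\label{eq-H}
H_A^\tau(\sigma)=-\Big(\sum_{\{u,v\}\in E(A)}\one_{\sigma_u=\sigma_v}+\sum_{(u,v)\in\partial A}\one_{\sigma_u=\tau_v}+\epsilon\sum_{v\in A}h_{\sigma_v,v}\Big),\qquad\sigma\in\{1,\dots,q\}^A.
\end{equation}
A constant boundary condition is denoted by its value, so $\tau=0$ is the free one. At temperature $T=1/\beta>0$ the Gibbs measure $\mu_A^\tau$ is proportional to $e^{-\beta H_A^\tau}$. At $T=0$ it is uniform on the minimizers of $H_A^\tau$. The boundary influence is
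$$m_N=\max_{\tau,\tau',k}\big|\mu^\tau_{\Lambda_N}(\sigma_o=k)-\mu^{\tau'}_{\Lambda_N}(\sigma_o=k)\big|.$$

Imry and Ma \cite{IM75} predicted that weak random fields destroy discrete symmetry breaking in dimension two and preserve it in higher dimensions. The first half was proved in \cite{AW90}; see \cite{DHP21} for quantitative versions. The second half was proved for the random field Ising model (RFIM) in \cite{Imbrie85,BK88}. Ding and Zhuang \cite{DZ21} found a short proof, which also gives long range order for the RFPM when $T$ and $\epsilon$ are sufficiently small. Their method was extended to a general class of models with a local symmetry between the phases in \cite{CZLZ25}. For the RFIM, order is now known at every temperature below the pure critical temperature if the disorder is weak enough \cite{DLX22}, and exponential decay is known above that temperature \cite{DSS21}.

These results leave open how order is lost as the disorder grows. No known correlation inequality gives monotonicity in $\epsilon$. To our knowledge, for neither model on $\Z^3$ was it known that the ground state has a single threshold, that there is no intermediate phase, or what the order of the transition is. For the RFPM the last question has long been discussed in physics. Blankschtein, Shapir and Aharony \cite{BSA84} argued that random fields raise the number of states needed for a first order transition, while the $1/q$ expansion of Goldschmidt and Xu \cite{GX85} points to a first order transition. Ground state computations in dimension three indicate a continuous transition for $q=3$ and $q=4$ \cite{KBPW22,KW25}, in which case a tricritical point is expected on the phase boundary.

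We answer all three questions for large $q$. The first theorem covers the whole quadrant of parameters.

\begin{theorem}\label{thm-sharp}
For $d\geq3$ there are $c>0$ and $q_0$ such that for every $q\geq q_0$ there is a compact set $\cO\subset[0,\infty)^2$ with the following properties.
\begin{enumerate}
\item[(i)] If $(T,\epsilon)\in\cO$, then $\E\mu^1_{\Lambda_N}(\sigma_v=1)\geq1-q^{-c}$ for all $N$ and all $v\in\Lambda_N$.
\item[(ii)] If $(T,\epsilon)\notin\cO$, then $\E m_N\leq C'e^{-c'N}$ for all $N$, where $c',C'>0$ depend on $d,q,T,\epsilon$.
\item[(iii)] If $(T,\epsilon)\in\cO$ and $0\leq s\leq1$, then $(T,s\epsilon)\in\cO$ and $(sT,s\epsilon)\in\cO$.
\end{enumerate}
\end{theorem}

Let $\Gamma$ be the set consisting of the last point of $\cO$ on each ray from $(0,0)$. To locate it, put $x=T\log q$ and $y=\epsilon\sqrt{2\log q}$, and define
\begin{equation}\label{eq-psi}
\psi=\psi(T,\epsilon)=\inf_{s\geq T,\,s>0}\Big(s\log q+\frac{\epsilon^2}{2s}\Big)=\begin{cases}y,&y\geq2x,\\ x+y^2/(4x),&y<2x.\end{cases}
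\end{equation}

\begin{theorem}\label{thm-first}
In the setting of Theorem~\ref{thm-sharp}, $\Gamma$ is a continuous curve joining the two axes. At every point of $\Gamma$ the free measure is disordered:
$$\E\mu^0_{\Lambda_N}(\sigma_u=\sigma_v)\leq q^{-c}\quad\text{for all $N$ and all distinct }u,v\in\Lambda_N,$$
and the limiting free energy is not differentiable along the ray through that point. Moreover, $\sup_\Gamma|\psi-d|\to0$ as $q\to\infty$.
\end{theorem}

Since $\Gamma\subset\cO$, the $q$ ordered phases coexist with a disordered phase along all of $\Gamma$, so there is no tricritical point. The limiting curve consists of the segment $y=d$, $0\leq x\leq d/2$, and the elliptic arc $y=2\sqrt{x(d-x)}$, $d/2\leq x\leq d$. In particular the ground state has a sharp threshold
$$\epsilon_c=(1+o(1))\frac{d}{\sqrt{2\log q}}.$$
At the other endpoint $\epsilon=0$ we recover the first order transition of the pure model \cite{KS82,LMMRS91}.

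Finally, within each phase, correlations decay at a rate that does not deteriorate at the transition.

\begin{theorem}\label{thm-mix}
In the same setting, let $a=1$ and $(T,\epsilon)\in\cO$, or let $a=0$ and $(T,\epsilon)\in\Gamma$. Then $\mu^a_{\Lambda_N}$ converges weakly almost surely as $N\to\infty$. For all $N,k,l$ and distinct $u,v\in\Lambda_N$,
$$\E\big|\mathrm{Cov}_{\mu^a_{\Lambda_N}}(\one_{\sigma_u=k},\one_{\sigma_v=l})\big|\leq\exp\big(-|u-v|_\infty^{\gamma}\big),\qquad\gamma=\frac1{2d+2}.$$
\end{theorem}

\begin{remark}
The number $q_0$ is large, and we obtain nothing about the transition of the RFIM or of the RFPM with few states. We do not classify all Gibbs states in $\cO$, and the rate in Theorem~\ref{thm-mix} is presumably not optimal.
\end{remark}

\section{Overview of the proof}

The ordered phase gains energy about $d$ per vertex. In the disordered phase a typical vertex ignores its neighbors and contributes
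$$\psi_v=T\log\sum_{k=1}^qe^{\beta\epsilon h_{k,v}}\qquad(\psi_v=\epsilon\max_kh_{k,v}\text{ if }T=0).$$
This is the free energy of Derrida's random energy model \cite{Derrida81}, with the sign reversed. By its solution (see \cite[Section 9.1]{Bovier06}),
\begin{equation}\label{eq-REM}
(1-o(1))\psi\leq\E\psi_v\leq\psi\qquad\text{as }q\to\infty.
\end{equation}
The error is uniform in $(T,\epsilon)$, because $\psi$ and $\E\psi_v$ are homogeneous of degree one and 1-Lipschitz in each of $x,y$. This explains the curve $\psi=d$. Most of the proof takes place in the region
$$\cR=\{(T,\epsilon):\psi\leq d+0.02\},\qquad\text{where}\quad T\leq\frac{d+1}{\log q}\quad\text{and}\quad\epsilon^2\leq\frac{(d+1)^2}{\log q}.$$

In \cite{DZ21} a droplet $A$ is erased by permuting the spins and the fields in $A$ simultaneously. The resulting change of the free energy is centered, and it is bounded uniformly in $A$ by the coarse graining of \cite{Chalker83,FFS84}. No permutation turns an ordered droplet into a disordered one, so we \emph{integrate out} the field in $A$ instead. The change is again centered and has the same sub-Gaussian increments. The Peierls argument then needs two inputs: a lower bound on the mean free energy of the surrounding phase in $A$, and an upper bound on the random free energy of the droplet. Both must hold for every shape, with exactly the same volume term and with a small boundary error.

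We show that a contour model satisfies both bounds as soon as its contours are rare. A thermodynamically unfavorable phase is made to have rare contours by rewarding the vertices outside them. The reward is tuned so that the two volume terms agree, and an induction on the allowed contour size, alternating between the phases, removes the circularity. Contour models with a volume parameter go back to Pirogov and Sinai \cite{PS75}, and truncated models and stable phases to Zahradn\'ik \cite{Zah84}. Unlike those works, we use no convergent expansion.

The outcome is that at each point of $\cR$ at least one phase needs no reward. Convexity then produces a single curve. Outside $\cO$ the ordered phase needs a strictly positive reward, so ordered clusters pay for their volume. This is what controls boundary conditions that depend on the disorder.

Throughout, $c,C>0$ depend only on $d$ and may change from line to line, and $q$ is large in terms of $d$. We use Gaussian concentration \cite[Theorem 3.25]{vH16}: an $L$-Lipschitz function $\Phi$ of a standard Gaussian vector satisfies
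\begin{equation}\label{eq-conc}
\E e^{t(\Phi-\E\Phi)}\leq e^{t^2L^2/2}\qquad(t\in\mathbb R).
\end{equation}
We also use the tail form of Dudley's inequality \cite[Theorem 8.1.6]{Ver18}.

\begin{lemma}\label{lem-Dudley}
Let $(\Omega,\rho)$ be a finite metric space with covering numbers $\mathcal N(r)$. Suppose that $\E e^{t(V_i-V_j)}\leq e^{t^2\rho(i,j)^2}$ for all $i,j\in\Omega$ and $t\in\mathbb R$. Then for $u\geq0$, with probability at least $1-2e^{-u^2}$,
$$\max_{i,j}|V_i-V_j|\leq C\Big(\int_0^\infty\sqrt{\log\mathcal N(r)}\,dr+u\,\mathrm{diam}(\Omega)\Big).$$
\end{lemma}

\section{A Peierls estimate for the two phases}\label{sec-Peierls}

In this section $T>0$. We use the isoperimetric inequality $|\partial A|\geq2d|A|^{(d-1)/d}$ and its relative form
\begin{equation}\label{eq-iso}
\min(|Q\cap A|,|Q\setminus A|)\leq C\ell\,|\partial A\cap E(Q)|
\end{equation}
for boxes $Q$ with sides between $\ell$ and $2\ell$. The \emph{inner boundary} of $A$ is the set of its vertices adjacent to $A^c$. The prefix $*$ refers to adjacency at $\ell_\infty$-distance one.

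Let $\fA$ be the family of finite connected sets that have at least two vertices and a connected complement. The inner boundary of any $A\in\fA$ is $*$-connected. This follows from \cite[Lemma 1]{Timar13}, applied to the minimal cutset $\partial A$ and the cycles bounding unit squares.

\subsection{Graphical representations}

For $a\in\{0,1,\dots,q\}$ define
$$Z^a(A)=e^{-\beta|\partial A|\one_{a\neq0}/2}\sum_\sigma e^{-\beta H_A^a(\sigma)},\qquad F^a(A)=T\log Z^a(A).$$
The exponent of each term equals $\beta\big(\sum_{v\in A}u_v^a(\sigma_v)+\sum_{\{u,v\}\in E(A)}g^a(\sigma_u,\sigma_v)\big)$, where
\begin{align*}
u_v^0(k)&=\epsilon h_{k,v},&g^0(k,l)&=\one_{k=l},\\
u_v^a(k)&=\epsilon h_{k,v}+d(2\cdot\one_{k=a}-1),&g^a(k,l)&=\one_{k\neq a}\one_{l\neq a}(1+\one_{k=l})\qquad(a\neq0).
\end{align*}
For $a\neq0$ this follows from $\one_{k=l}=\one_{k=a}+\one_{l=a}-1+g^a(k,l)$. Since $g^a\geq0$, the function $F^a$ is superadditive on disjoint sets. Hence
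$$f=\lim_{N\to\infty}\E F^a(\Lambda_N)/|\Lambda_N|$$
exists, and it does not depend on $a$. Both $f$ and $\E F^a(A)$ extend to Lipschitz functions of $(T,\epsilon)\in[0,\infty)^2$.

As in \cite{ES88}, we add a set $\omega\subset E(A)$ of \emph{open} edges and give $(\sigma,\omega)$ the weight
\begin{equation}\label{eq-weight}
w^a(\sigma,\omega)=\prod_{v\in A}e^{\beta u_v^a(\sigma_v)}\prod_{\{u,v\}\in\omega}\big(e^{\beta g^a(\sigma_u,\sigma_v)}-1\big).
\end{equation}
The total weight is $Z^a(A)$ and the spin marginal is $\mu_A^a$. We use the same symbol for the extended measure. A \emph{cluster} is a component of $\omega$ with at least two vertices. For $a=0$ the clusters are monochromatic, and for $a\neq0$ they contain no spin equal to $a$.

The \emph{hull} of a cluster is its union with the finite components of its complement in $\Z^d$. Hulls belong to $\fA$, and any two are nested or disjoint. A cluster contains the inner boundary of its hull, and all edges leaving the hull are closed. The maximal hulls are called \emph{contours}, and a vertex is \emph{covered} if it lies in a contour.

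For $A\in\fA$ and $\lambda\geq0$, let $W_\lambda^a(A)$ be the sum of $w^a(\sigma,\omega)e^{\beta\lambda|\cC|}$ over the configurations on $A$ in which some cluster $\cC$ has hull $A$. Put $W^a=W_0^a$.

For $1\leq n\leq\infty$ and $\lambda\geq0$, the \emph{model} $(a,n,\lambda)$ on a finite set $\Lambda$ allows only those configurations whose contours are contained in $\Lambda$ and have at most $n$ vertices. It multiplies \eqref{eq-weight} by $e^{\beta\lambda}$ for each uncovered vertex. Its partition function is
\begin{equation}\label{eq-polymer}
Z_\lambda^{a,n}(\Lambda)=\sum_{\mathcal A}\ \prod_{A\in\mathcal A}W^a(A)\prod_{v\in\Lambda\setminus\bigcup\mathcal A}e^{\beta\lambda}Z^a(\{v\}),
\end{equation}
where $\mathcal A$ runs over families of disjoint sets $A\in\fA$ with $A\subset\Lambda$ and $|A|\leq n$. Thus $F_\lambda^{a,n}=T\log Z_\lambda^{a,n}$ is superadditive, and $f_\lambda^{a,n}=\lim\E F_\lambda^{a,n}(\Lambda_N)/|\Lambda_N|$ exists. We have $Z_0^{a,n}(\Lambda)\leq Z^a(\Lambda)$, with equality if $\Lambda^c$ is connected and $|\Lambda|\leq n$. We write $\Q$ for the joint law obtained by sampling $h$ from $\P$ and then $(\sigma,\omega)$ from the model under discussion.

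\begin{lemma}\label{lem-wall}
If $A\in\fA$, $|A|\leq n$ and $\lambda\geq0$, then
$$W_\lambda^0(A)\leq e^{-\beta|\partial A|/2}\sum_{k=1}^qZ_\lambda^{k,n-1}(A),\qquad W^1(A)\leq e^{-\beta|\partial A|/2}Z_0^{0,n}(A).$$
\end{lemma}

\begin{proof}
In a configuration counted by $W^0_\lambda(A)$ the inner boundary has a single spin value $k$. Moreover $|\cC|$ is at most the number $M(\sigma)$ of vertices joined to the inner boundary by a path of spins $k$. For such $\sigma$,
$$\sum_\omega w^0(\sigma,\omega)=e^{-\beta|\partial A|/2}\sum_\omega w^k(\sigma,\omega).$$
In every nonzero term on the right these $M(\sigma)\geq1$ vertices are uncovered. So the contours there have at most $n-1$ vertices, and the reward is at least $e^{\beta\lambda M(\sigma)}$. This proves the first bound.

In a configuration counted by $W^1(A)$ no spin on the inner boundary equals $1$. Hence $H_A^1(\sigma)=H_A^0(\sigma)$, which gives the second bound.
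\end{proof}

\subsection{Upper tail on conditional free energies}

Call a function of finitely many of the vectors $h_v$ \emph{regular} if it is $\epsilon$-Lipschitz in each of them. All the functions $F$ above are regular, because their gradient in $h_v$ is $\epsilon$ times a probability vector. Write $h_A=(h_v)_{v\in A}$. A \emph{fluctuation process} is a family $X(A)$, indexed by the finite sets, such that $X(A)$ is a regular function of $h_A$ and
$$X(\emptyset)=0,\qquad\E(X(A)\mid h_{A'})=X(A')\quad\text{for }A'\subset A.$$
An example is $\E(G\mid h_A)-\E G$ for a regular $G$. Averages of fluctuation processes are fluctuation processes. By the Arzel\`a--Ascoli theorem and dominated convergence, every sequence of them has a subsequence converging pointwise to a fluctuation process.

Given fluctuation processes $X_1,\dots,X_q$ and a regular function $G$, define
$$\widehat X(A)=T\log\sum_{k=1}^qe^{\beta X_k(A)},\qquad Y(A)=\E(G\mid h_{A^c})-G.$$
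Conditionally on $h_{A\cap A'}$, the difference $X_k(A)-X_k(A\cap A')$ is centered and $\epsilon|A\setminus A'|^{1/2}$-Lipschitz. Conditionally on $h_{(A\cup A')^c}$, the difference $Y(A)-Y(A\cup A')$ is centered and $\epsilon|A'\setminus A|^{1/2}$-Lipschitz. By \eqref{eq-conc} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-increments}
\E e^{t(X_k(A)-X_k(A'))}\leq e^{t^2\epsilon^2|A\triangle A'|},\qquad\E e^{t(Y(A)-Y(A'))}\leq e^{t^2\epsilon^2|A\triangle A'|}.
\end{equation}

A connected set $A$ has \emph{class} $j$ if $2^j\leq|\partial A|<2^{j+1}$. Its $\ell_\infty$-diameter is at most $|\partial A|/4<2^{j-1}$. A \emph{$j$-cube} is a set $2^jz+\{0,\dots,2^j-1\}^d$ with $z\in\Z^d$. Distinct $j$-cubes are \emph{separated} if their indices $z$ are congruent modulo $2$; their $2^{j-1}$-neighborhoods are then disjoint. For a $j$-cube $B$, let $\fA(B)$ consist of the sets of class $j$ in $\fA$ that meet $B$.

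\begin{lemma}\label{lem-tail}
We have $|\fA(B)|\leq e^{C2^j}$ for every $j$-cube $B$. If $(T,\epsilon)\in\cR$ and $B_1,\dots,B_m$ are separated $j$-cubes, then with probability at least $1-q^{-cm2^{j/2}}$,
\begin{equation}\label{eq-tail}
\sum_i\widehat X(A_i)+Y\Big(\bigcup_iA_i\Big)\leq0.47\sum_i|\partial A_i|\qquad\text{for all choices of }A_i\in\fA(B_i).
\end{equation}
\end{lemma}

\begin{proof}
Put $n=2^{j+1}$. We first recall the coarse graining of \cite{FFS84}. For an integer $1\leq\ell\leq\sqrt n$, tile $\Z^d$ by cubes of side $\ell$. For $A\in\fA(B)$ let $A^{(\ell)}$ be the union of the tiles that are at least half filled by $A$. By \eqref{eq-iso}, $|A\triangle A^{(\ell)}|\leq Cn\ell$.

The set $A^{(\ell)}$ is determined by the pairs of adjacent tiles of which exactly one belongs to it. By \eqref{eq-iso} each such pair contains at least $c\ell^{d-1}$ edges of $\partial A$, so there are at most $M=\lceil Cn/\ell^2\rceil$ pairs. A $*$-walk of at most $2n$ steps traverses the inner boundary of $A$. List the pairs in the order in which the walk meets them. The first has at most $(Cn)^d$ positions. In units of $\ell$, the successive displacements have total length at most $C(M+n/\ell)\leq CM\ell$. Hence the number of possible sets $A^{(\ell)}$ is at most
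$$(Cn)^d(C\ell)^{CM}\leq\exp\big(Cn\ell^{-2}\log(2\ell)\big).$$
The case $\ell=1$ bounds $|\fA(B)|$. In the metric $|A\triangle A'|^{1/2}$, the space $\fA(B)\cup\{\emptyset\}$ has diameter at most $Cn^{3/4}$. Summing over dyadic $\ell$, its entropy integral is at most
$$C\sum_\ell\sqrt{n\ell}\,\sqrt{n\ell^{-2}\log(2\ell)}\leq Cn.$$

Fix $k_1,\dots,k_m$ and consider $V=\sum_iX_{k_i}(A_i)+Y(\bigcup_iA_i)$, indexed by $\prod_i(\fA(B_i)\cup\{\emptyset\})$. The terms $X_{k_i}$ depend on disjoint regions. By \eqref{eq-increments}, Lemma~\ref{lem-Dudley} applies with $\rho=2\epsilon(\sum_i|A_i\triangle A_i'|)^{1/2}$. Products of covers show that the entropy integral is at most $C\epsilon mn$, and the diameter is at most $C\epsilon\sqrt m\,n^{3/4}$. Since $V$ vanishes at $(\emptyset,\dots,\emptyset)$ and $\epsilon^2\leq C/\log q$,
\begin{equation}\label{eq-V}
\P(\max V>mn/200)\leq q^{-cm\sqrt n}.
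\end{equation}
The same bound holds for $Y(\bigcup_iA_i)$ alone. Note that $mn/200\leq0.01\sum_i|\partial A_i|$.

If $n\geq n_0(d)$, we can sum \eqref{eq-V} over the $q^m$ choices of the $k_i$. The lemma then follows from $\widehat X\leq\max_kX_k+T\log q$ and $T\log q\leq d+1$.

If $n<n_0$, the sum over spin values needs a sharp constant. Let $s_0$ attain the infimum in \eqref{eq-psi}, and let $s=s_0|A|^{1/2}\geq T$. By \eqref{eq-conc},
$$\E e^{\widehat X(A)/s}\leq\sum_k\E e^{X_k(A)/s}\leq qe^{\epsilon^2|A|/(2s^2)}=e^{\psi|A|^{1/2}/s}.$$
Since $|A|\geq2$ and $d\geq3$, isoperimetry gives
$$\psi|A|^{1/2}\leq(1+0.02/3)\,2^{-7/6}|\partial A|\leq0.45|\partial A|.$$
Also $s\leq s':=C/\log q$, so Jensen's inequality gives $\E\exp((\widehat X(A)-0.45|\partial A|)/s')\leq1$. By independence, for each of the at most $C^m$ choices of the $A_i$,
$$\P\Big(\sum_i\big(\widehat X(A_i)-0.45|\partial A_i|\big)>0.01m\Big)\leq q^{-cm}.$$
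A union bound and \eqref{eq-V} for $Y$ finish the proof.
\end{proof}

\subsection{Sparsity of contours}

Let $A_v$ denote the contour containing $v$, with $A_v=\emptyset$ if $v$ is uncovered.

\begin{lemma}\label{lem-Peierls}
Let $(T,\epsilon)\in\cR$, and consider the model $(a,n,\lambda)$ on a finite set $\Lambda$. Suppose that there are $\varphi\in\mathbb R$ and fluctuation processes $X_1,\dots,X_q$ such that, for all $A\in\fA$ with $A\subset\Lambda$ and $|A|\leq n$,
\begin{align}
T\log W^a(A)&\leq\varphi|A|-0.49|\partial A|+\widehat X(A),\label{eq-H1}\\
\E F_\lambda^{a,n}(A)&\geq\varphi|A|-0.01|\partial A|.\label{eq-H2}
\end{align}
Then for separated $j$-cubes $B_1,\dots,B_m$,
\begin{equation}\label{eq-Peierls}
\Q(\text{each $B_i$ meets a contour of class }j)\leq q^{-cm2^{j/2}}.
\end{equation}
In particular $\E_\Q|A_v|\leq q^{-c}$ for every $v\in\Lambda$.
\end{lemma}

\begin{proof}
Write $F=F_\lambda^{a,n}$ and $G=F(\Lambda)$. Let $A_i\in\fA(B_i)$ be allowed contours, with union $U$. By superadditivity,
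$$\E(G\mid h_{U^c})\geq F(\Lambda\setminus U)+\sum_i\E F(A_i).$$
By \eqref{eq-polymer}, the probability $p$, given $h$, that all the $A_i$ are contours satisfies
$$T\log p=\sum_iT\log W^a(A_i)+F(\Lambda\setminus U)-G\leq\sum_i\big(\widehat X(A_i)-0.48|\partial A_i|\big)+Y(U).$$
On the event \eqref{eq-tail} this gives $p\leq\exp(-0.01\beta m2^j)$. There are at most $e^{Cm2^j}$ choices of the $A_i$, and $\beta\geq c\log q$, so \eqref{eq-Peierls} follows. For the last claim, take $m=1$, use $|A|\leq|\partial A|^{3/2}$, and sum over $j$.
\end{proof}

The next lemma is a greedy lattice animal bound, proved by a covering argument of the kind used in \cite{CGGK93}. Put $\delta=1/(2000d)$.

\begin{lemma}\label{lem-sparse}
Fix $\alpha\in(0,1]$. For $j\geq0$ let $\mathcal X_j$ be a random collection of $j$-cubes. Suppose that any $m$ separated $j$-cubes all belong to $\mathcal X_j$ with probability at most $\exp(-\kappa m2^{\alpha j})$, where $\kappa\geq\kappa_0(d,\alpha)$. Fix $v$ and $n$. The probability that some $*$-connected set $S\ni v$ with $|S|=n$ has at least $\delta n$ vertices in cubes of $\bigcup_j\mathcal X_j$ is at most $\exp(-c\kappa n^{\alpha/(d+1)})$, with $c=c(d,\alpha)>0$.
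\end{lemma}

\begin{proof}
Let $\ell_j=2^{(j+1)(d+1)}$ and $m_j=\lceil\delta n/\ell_j\rceil$. For some $j$, such a set $S$ has at least $\delta n2^{-j-1}$ vertices in cubes of $\mathcal X_j$. It therefore meets $m_j$ separated cubes of $\mathcal X_j$.

Traverse $S$ by a $*$-walk from $v$ of at most $2n$ steps, and record its position every $\ell_j$ steps. There are at most $(C\ell_j^d)^{Cm_j}$ possible records. Each record confines $S$ to at most $Cm_j\ell_j^d$ cubes, from which $m_j$ can be chosen in at most $(C\ell_j^d)^{m_j}$ ways. So the probability is at most
$$\sum_j\exp\big(C(j+1)m_j-\kappa m_j2^{\alpha j}\big)\leq\sum_j\exp(-\kappa m_j2^{\alpha j}/2).$$
It remains to observe that $m_j2^{\alpha j}$ is at least $2^{\alpha j}$, and also at least $m_j^{\alpha/(d+1)}2^{\alpha j}\geq cn^{\alpha/(d+1)}$.
\end{proof}

\section{Long range order and phase coexistence}

\subsection{Existence of a stable phase}

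In this subsection $(T,\epsilon)\in\cR$ and $T>0$. Call a model $(a,n,\lambda)$ \emph{pure} if $\E_\Q|A_v|\leq1/\log q$ for every finite $\Lambda$ and every $v\in\Lambda$. Lemma~\ref{lem-Peierls} deduces purity from bounds on free energies. We now go in the other direction.

\begin{lemma}\label{lem-shape}
There is a constant $C_1=C_1(d)$ for which the following holds with $\eta=C_1/\log q$. If $(a,n,\lambda)$ is pure, then there is a fluctuation process $X$ such that for all finite $A$,
\begin{equation}\label{eq-shape}
\E F_\lambda^{a,n}(A)\geq f_\lambda^{a,n}|A|-\eta|\partial A|,\qquad F_\lambda^{a,n}(A)\leq f_\lambda^{a,n}|A|+\eta|\partial A|+X(A).
\end{equation}
\end{lemma}

\begin{proof}
Write $F=F_\lambda^{a,n}$ and consider the model on $\Lambda=\Lambda_N$. Assign each edge to its lexicographically smaller endpoint. Let $\xi_v$ consist of $\sigma_v$ and the states of the edges assigned to $v$. With $\mathsf H$ denoting Shannon entropy under $\Q$, put
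$$b_v=\E_\Q\Big(u_v^a(\sigma_v)+\lambda\one_{v\text{ uncovered}}+\sum_{\substack{\{v,v'\}\in\omega\\ v<v'}}T\log\big(e^{\beta g^a(\sigma_v,\sigma_{v'})}-1\big)\Big)+T\,\mathsf H\big(\xi_v\mid h,(\xi_{u})_{u<v}\big).$$
The numbers $b_v$ are bounded uniformly in $N$. By the chain rule, $\sum_{v\in\Lambda}b_v=\E F(\Lambda)$. We claim that
\begin{equation}\label{eq-restrict}
\E F(S)\geq\sum_{v\in S}b_v-\eta|\partial S\cap E(\Lambda)|\qquad\text{for every }S\subset\Lambda.
\end{equation}

To see this, close all edges in the contours that contain an edge of $\partial S$, and restrict the result to $S$. Each remaining contour that meets $S$ is contained in $S$. So we obtain an allowed configuration $\zeta$ on $S$, and uncovered vertices remain uncovered. An open edge contributes at most $2$ to $T\log w^a$. The expected loss from the closed edges is therefore at most $2d\sum\E_\Q|A_u|$, summed over $e=(u,v)\in\partial S\cap E(\Lambda)$.

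For each such $e$ let $\Pi_e=(A_u,\omega\cap E(A_u))$. It takes at most $C^m$ values with $|A_u|=m$, so $\mathsf H(\Pi_e)\leq C(1+\E_\Q|A_u|)\leq C$. The variables $(\xi_v)_{v\in S}$ are determined by $\zeta$ and the $\Pi_e$. Since conditioning decreases entropy,
$$\mathsf H(\zeta\mid h)\geq\sum_{v\in S}\mathsf H\big(\xi_v\mid h,(\xi_u)_{u<v}\big)-C|\partial S\cap E(\Lambda)|.$$
Now use the law of $\zeta$ given $h$ in the Gibbs variational inequality on $S$, and average over $h$. Purity and $T\leq C/\log q$ give \eqref{eq-restrict}.

Fix $A$ and let $z$ range over $\Lambda_{N-\lfloor\sqrt N\rfloor}$. For large $N$ we have $A+z\subset\Lambda$, and the average over $z$ of $\sum_{v\in A+z}b_v$ tends to $f_\lambda^{a,n}|A|$. Taking $S=A+z$ in \eqref{eq-restrict} proves the first inequality in \eqref{eq-shape}.

For the second, let $G_z=F(\Lambda-z)$. Superadditivity gives
$$\E(G_z\mid h_A)\geq F(A)+\E F(\Lambda\setminus(A+z)).$$
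By \eqref{eq-restrict} with $S=\Lambda\setminus(A+z)$,
$$F(A)\leq\E(G_z\mid h_A)-\E G_z+\sum_{v\in A+z}b_v+\eta|\partial A|.$$
The average over $z$ of $\E(G_z\mid h_A)-\E G_z$ is a fluctuation process. Let $X$ be a subsequential limit as $N\to\infty$.
\end{proof}

We fix this $\eta$ and take $q$ so large that $\eta\leq0.005$.

\begin{lemma}\label{lem-tune}
Fix $a,n,\varphi$, and suppose that \eqref{eq-H1} holds for all $A\in\fA$ with $|A|\leq n$. Then there is $\lambda\geq0$ such that $(a,n,\lambda)$ is pure and $f_\lambda^{a,n}=\max(\varphi,f_0^{a,n})$. If $f_0^{a,n}>\varphi$, one can take $\lambda=0$.
\end{lemma}

\begin{proof}
Consider the set of $\lambda\geq0$ such that $\E F_\lambda^{a,n}(A)\geq\varphi|A|-\eta|\partial A|$ for all finite $A$. It is closed. It contains all large $\lambda$, by the term of \eqref{eq-polymer} without contours. Let $\lambda$ be its minimum. Then $f_\lambda^{a,n}\geq\varphi$, and the model is pure by Lemma~\ref{lem-Peierls}.

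Put $t=\min(\lambda,f_\lambda^{a,n}-\varphi)$. By Lemma~\ref{lem-shape}, for every finite $A$,
$$\E F_{\lambda-t}^{a,n}(A)\geq\E F_\lambda^{a,n}(A)-t|A|\geq\varphi|A|-\eta|\partial A|.$$
Minimality forces $t=0$. Thus either $\lambda=0$, or $\varphi=f_\lambda^{a,n}\geq f_0^{a,n}$. Both claims follow.
\end{proof}

For $a\in\{0,1\}$, we say that phase $a$ is \emph{stable} if
\begin{equation}\label{eq-stable}
\E F^a(A)\geq f|A|-\eta|\partial A|\qquad\text{for all finite }A.
\end{equation}

\begin{proposition}\label{prop-stable}
At least one of the phases $0,1$ is stable. Moreover, for each $a\in\{0,1\}$ there are $\lambda_a\geq0$ and a fluctuation process $X^a$ such that for all finite $A$,
\begin{equation}\label{eq-both}
\E F_{\lambda_a}^{a,\infty}(A)\geq f|A|-\eta|\partial A|,\qquad F_{\lambda_a}^{a,\infty}(A)\leq f|A|+\eta|\partial A|+X^a(A).
\end{equation}
\end{proposition}

\begin{proof}
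Enumerate the pairs $(a_i,n_i)$, $i\geq1$, as $(0,1),(1,1),(0,2),(1,2),\dots$. Put $\varphi_0=-1$ and $\varphi_i=\max(\varphi_{i-1},f_0^{a_i,n_i})$. We construct pure models $(a_i,n_i,\lambda^{(i)})$ with limiting free energy $\varphi_i$, such that $\lambda^{(i)}=0$ whenever $\varphi_i>\varphi_{i-1}$.

By Lemma~\ref{lem-tune} it suffices to check \eqref{eq-H1} for the $i$th pair with $\varphi=\varphi_{i-1}$. This is vacuous if $n_i=1$. Otherwise apply the upper bound of Lemma~\ref{lem-shape} to the preceding model. It remains true with the reward removed. If $a_{i-1}=1$, permuting the spin values gives such a bound for every label $k\geq1$. Inserting these bounds in Lemma~\ref{lem-wall} gives \eqref{eq-H1}, and completes the construction.

The levels $\varphi_i$ increase to a limit $\varphi_\infty\leq f$. For fixed $N$ and large $i$, \eqref{eq-shape} gives $\E F^{a_i}(\Lambda_N)\leq\varphi_\infty|\Lambda_N|+\eta|\partial\Lambda_N|$. Hence $\varphi_\infty=f$. The rewards $\lambda^{(i)}$ are bounded, by \eqref{eq-shape} with $A=\{o\}$. Subsequential limits of the rewards and of the fluctuation processes, along odd and along even $i$, give \eqref{eq-both}.

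Finally, $\varphi_1>\varphi_0$, so every level $\varphi_i$ was first reached by a pure model with zero reward. For the label $a$ of that model, $\E F^a(A)\geq\varphi_i|A|-\eta|\partial A|$ for all finite $A$. One label occurs for infinitely many $i$, and that phase is stable.
\end{proof}

\subsection{The stable phases and the transition curve}

We now include $T=0$. Let $\cS_a$ be the set of $(T,\epsilon)\in\cR$ at which \eqref{eq-stable} holds. These sets are closed. The points with $T>0$ are dense in $\cR$, so $\cS_0\cup\cS_1=\cR$. We define
$$\cO=\cS_1.$$

On $\cS_a$ with $T>0$, Lemma~\ref{lem-Peierls} applies to $\mu_\Lambda^a$ for every box $\Lambda$, with $\varphi=f$. Indeed, \eqref{eq-H1} follows from \eqref{eq-both} and Lemma~\ref{lem-wall}, and \eqref{eq-H2} follows from stability.

If $(0,\epsilon)\in\cS_a$ and $\Lambda$ is fixed, the same is true at $(T,\epsilon)$ for all sufficiently small $T>0$. Such points lie in $\cR$, and \eqref{eq-H2} consists of finitely many inequalities that are strict at $T=0$. The finite-volume Gibbs measures are continuous as $T\downarrow0$. So the estimates in the next two proofs need only be checked for $T>0$.

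\begin{lemma}\label{lem-local}
Let $u,v\in\Lambda_N$ be distinct, and put $p_v=\mu^0_{\{v\}}$. On $\cS_1$ we have $\E\mu^1_{\Lambda_N}(\sigma_v\neq1)\leq q^{-c}$. On $\cS_0$ we have
$$\E\mu^0_{\Lambda_N}(\sigma_u=\sigma_v)\leq q^{-c},\qquad\E\big\|\mu^0_{\Lambda_N}(\sigma_v\in\cdot)-p_v\big\|_{\mathrm{TV}}\leq q^{-c}.$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-Peierls}, a given vertex is isolated in $\omega$ with $\Q$-probability at least $1-q^{-c}$. Given $h$ and $\omega$, the spins at isolated vertices $v$ are independent with laws $\mu^a_{\{v\}}$. The claims for $a=0$ follow, since $\E\sum_kp_u(k)p_v(k)=1/q$. For $a=1$, use
$$\mu^1_{\{v\}}(\sigma_v\neq1)\leq e^{\beta(\psi_v-\epsilon h_{1,v}-2d)}.$$
By \eqref{eq-REM} and \eqref{eq-conc}, $\psi_v-\epsilon h_{1,v}\leq d+1$ with probability at least $1-q^{-c}$, and then the right side is at most $q^{-c}$.
\end{proof}

This proves Theorem~\ref{thm-sharp}(i). We shall see below that $\Gamma=\cS_0\cap\cS_1$, so Theorem~\ref{thm-mix} will follow once its conclusions are proved on $\cS_a$.

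\begin{proof}[Proof of Theorem~\ref{thm-mix}]
We use the exchange argument of disagreement percolation \cite{vdB93}. Take two independent samples $(\sigma,\omega)$ and $(\sigma',\omega')$ in the same field. Exchanging them on a component of $\omega\cup\omega'$ preserves the product of the weights \eqref{eq-weight}. Hence the absolute value of the covariance is at most the probability that $\omega\cup\omega'$ connects $u$ to $v$. In the same way, the total variation distance between $\mu^a_{\Lambda_N}$ and $\mu^a_{\Lambda_{N+1}}$ on $\Lambda_r$ is at most the probability that the union of their samples connects $\Lambda_r$ to $\Lambda_{N-1}^c$.

A self-avoiding path of $n\geq2$ vertices in $\omega\cup\omega'$ has at least half of its vertices covered in one of the samples. Let $\mathcal X_j$ consist of the $j$-cubes meeting a contour of class $j$. By \eqref{eq-Peierls} and Lemma~\ref{lem-sparse} with $\alpha=1/2$, such a path starts at a given vertex with averaged probability at most $2q^{-cn^\gamma}\leq e^{-n^\gamma}$. This proves the covariance bound. It also makes the expected distances summable in $N$, which proves almost sure convergence.
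\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-first} and Theorem~\ref{thm-sharp}(iii)]
\emph{Location of the phases.} We always have $f\geq d$ and $f\geq\E\psi_o$. On $\cS_0$, stability with $A=\{o\}$ gives $\psi\geq d-2d\eta$. On $\cS_1$ it gives
$$\E\psi_o\leq f\leq\E\max(d+\epsilon h_{1,o},\psi_o-d)+T\log2+2d\eta\leq d+o(1),$$
where we used \eqref{eq-conc} and $\E\psi_o\leq d+0.02$. By \eqref{eq-REM},
\begin{equation}\label{eq-location}
\psi\geq d-o(1)\ \text{ on }\cS_0,\qquad\psi\leq d+o(1)\ \text{ on }\cS_1.
\end{equation}
So the segment of any ray within $\cR$ starts in $\cS_1\setminus\cS_0$ and ends in $\cS_0\setminus\cS_1$.

\emph{One transition on each ray.} Parametrize a ray by $(T_0/J,\epsilon_0/J)$ with $J>0$. The function $J\mapsto Jf(T_0/J,\epsilon_0/J)$ is the free energy at $(T_0,\epsilon_0)$ with coupling constant $J$. It is a limit of convex finite-volume functions. Their subgradients include the expected number of agreeing edges per vertex, up to a boundary term, and limits of subgradients are subgradients. By Lemma~\ref{lem-local}, there is a subgradient at least $d(1-2q^{-c})$ at each point of $\cS_1$, and one at most $dq^{-c}$ at each point of $\cS_0$.

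By convexity, no point of $\cS_0$ on the ray is strictly closer to the origin than a point of $\cS_1$. The two closed sets cover the segment, so they cut it into two intervals with exactly one common point. The free energy is not differentiable there. Thus $\cO$ is star-shaped and $\Gamma=\cS_0\cap\cS_1$. This compact set avoids the origin and meets every ray once, so it is a continuous curve. Lemma~\ref{lem-local} and \eqref{eq-location} complete the proof of Theorem~\ref{thm-first}.

\emph{Monotonicity in $\epsilon$.} At fixed $T$ the function $f$ is convex in $\epsilon$. Any limit of averages over $v\in\Lambda_N$ of $D_v=\E\mu^a_{\Lambda_N}(h_{\sigma_v,v})$ is a subgradient. Let $\epsilon>0$ and $b=\epsilon/T\in(0,\infty]$. For $T>0$, Gaussian integration by parts gives
\begin{equation}\label{eq-IBP}
D_v=b\,\E\Big(1-\sum_k\mu^a_{\Lambda_N}(\sigma_v=k)^2\Big).
\end{equation}
On $\cS_1$, with $a=1$, this is at most $2bq^{-c}$. Also $D_v=\E\mu^1_{\Lambda_N}(h_{\sigma_v,v}-h_{1,v})\leq C\sqrt{\log q}\,q^{-c/2}$ by the Cauchy--Schwarz inequality. Hence $D_v\leq o(1)\min(b,1)$.

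On $\cS_0$, with $a=0$, we claim that $D_v\geq\frac12\min(b,1)$. The law of large numbers gives $\E\sum_kp_v(k)^2=o(1)$ uniformly for $b\leq1$. In that range the claim follows from \eqref{eq-IBP} and Lemma~\ref{lem-local}. For $b\geq1$, Lemma~\ref{lem-local} and the Cauchy--Schwarz inequality give $D_v=\E\sum_kp_v(k)h_{k,v}+o(1)$. The last expectation is nondecreasing in $b$, and at $b=1$ it equals $1-\E\sum_kp_v(k)^2=1-o(1)$. This proves the claim.

If $(T,\epsilon)\in\cS_1$, convexity now excludes $(T,\epsilon')\in\cS_0$ for $\epsilon/2\leq\epsilon'<\epsilon$. These points lie in $\cR$, hence in $\cS_1$. Iterating, and using that $\cS_1$ is closed, we obtain (iii).
\end{proof}

\section{Exponential decay outside the ordered region}

It remains to prove Theorem~\ref{thm-sharp}(ii). Fix $(T,\epsilon)\notin\cO$ with $T>0$. If $(0,\epsilon)\notin\cO$, then $(T,\epsilon)\notin\cO$ for small $T$, and all estimates below are uniform as $T\downarrow0$. So the case $T=0$ follows by a limit in finite volume.

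We use the representation \eqref{eq-weight} with $a=0$. For a boundary condition $\tau$ on a box $\Lambda$, an edge $(u,v)\in\partial\Lambda$ may also be open, with weight $(e^\beta-1)\one_{\sigma_u=\tau_v}$. A cluster is \emph{interior} if it is contained in $\Lambda$.

\subsection{A cluster bound for arbitrary boundary conditions}

If $(T,\epsilon)\in\cR$, the \emph{cell} of a cluster is its hull. Otherwise it is the vertex set of the cluster. For a possible cell $A$ and a number $\lambda>0$, put
$$K(A)=\frac1{Z^0(A)}\sum w^0(\sigma,\omega)e^{\beta\lambda|\cC|},$$
where the sum is over the configurations on $A$ in which some cluster $\cC$ has cell $A$. The edges leaving a cell are closed, and conditionally on this the configuration inside has the free law. Hence, for disjoint $A_1,\dots,A_m\subset\Lambda$ and every $\tau$,
\begin{equation}\label{eq-product}
\mu_\Lambda^\tau\Big(\prod_i\one\{A_i\text{ is the cell of an interior cluster }\cC_i\}\,e^{\beta\lambda|\cC_i|}\Big)\leq\prod_iK(A_i).
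\end{equation}
For a $j$-cube $B$ let $K_j(B)$ be the sum of $K(A)$ over the possible cells of class $j$ that meet $B$. These variables are independent for separated cubes.

\begin{lemma}\label{lem-K}
There is $\lambda>0$ such that $\E\min(1,K_j(B))\leq q^{-c2^{\gamma j}}$ for every $j$ and every $j$-cube $B$. If $(0,\epsilon)\notin\cO$, the same $\lambda$ works for all small $T$.
\end{lemma}

\begin{proof}
Suppose first that $(T,\epsilon)\in\cR$. Then phase $0$ is stable, and \eqref{eq-stable} fails for $a=1$ and some set $A_0$. Since $F_{\lambda_1}^{1,\infty}(A_0)\leq F^1(A_0)+\lambda_1|A_0|$, the first bound in \eqref{eq-both} gives
$$\lambda_1|A_0|\geq f|A_0|-\eta|\partial A_0|-\E F^1(A_0)>0.$$
The middle expression is continuous in $(T,\epsilon)$, including at $T=0$. So we can choose $0<\lambda\leq\lambda_1$ with the stated uniformity. By Lemma~\ref{lem-wall} and \eqref{eq-both},
\begin{equation}\label{eq-numerator}
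T\log W^0_\lambda(A)\leq f|A|-(0.5-\eta)|\partial A|+\widehat X(A).
\end{equation}

We next bound $Z^0(A)$ from below. Let $\Lambda$ be a box containing all sets of $\fA(B)$ and their neighbors, and put $G=F^0(\Lambda)$. We have
$$G+T\log\mu_\Lambda^0(\partial A\text{ is closed})=F^0(A)+F^0(\Lambda\setminus A)$$
and $\E(G\mid h_{A^c})\geq\E F^0(A)+F^0(\Lambda\setminus A)$. Stability therefore gives
\begin{equation}\label{eq-denominator}
F^0(A)\geq f|A|-\eta|\partial A|-Y(A)+T\log\mu_\Lambda^0(\partial A\text{ is closed}).
\end{equation}

Let $\mathcal E$ be the event that for some $A\in\fA(B)$ more than $|\partial A|/1000$ edges of $\partial A$ are open. The inner boundary of such an $A$ is $*$-connected and has between $2^j/(2d)$ and $2^{j+1}$ vertices, of which at least a fraction $\delta$ are covered. By \eqref{eq-Peierls} and Lemma~\ref{lem-sparse},
$$\Q(\mathcal E)\leq C2^{j(d+1)}q^{-c2^{\gamma j}}.$$
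After decreasing $c$, we get $\mu_\Lambda^0(\mathcal E)\leq1/2$ with probability at least $1-q^{-c2^{\gamma j}}$. Closing an edge divides the weight by at most $e^\beta$, and the map that closes $\partial A$ is at most $2^{|\partial A|}$-to-one. So on this event
$$\mu_\Lambda^0(\partial A\text{ is closed})\geq2^{-|\partial A|-1}e^{-\beta|\partial A|/1000}\geq e^{-0.002\beta|\partial A|}\qquad\text{for all }A\in\fA(B).$$
Combine this with \eqref{eq-numerator}, \eqref{eq-denominator} and Lemma~\ref{lem-tail} for $m=1$. With probability at least $1-q^{-c2^{\gamma j}}$ we obtain $K(A)\leq e^{-0.01\beta|\partial A|}$ for all $A\in\fA(B)$. Summing over $A$ proves the lemma in $\cR$.

Now suppose that $\psi>d+0.02$, and let $A$ be connected with $n\geq2$ vertices. Since $F^0(A)\geq\sum_{v\in A}\psi_v$, we have $K(A)\leq e^{\beta(\Phi+\lambda n)}$, where
$$\Phi=|E(A)|+T\log\sum_k\exp\Big(\beta\epsilon\sum_{v\in A}h_{k,v}\Big)-\sum_{v\in A}\psi_v.$$
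Isoperimetry gives $|E(A)|=dn-|\partial A|/2\leq d(n-\sqrt n)$. The second term has mean at most $\psi(T,\epsilon\sqrt n)\leq\sqrt n\,\psi$. By \eqref{eq-REM},
$$\E\Phi\leq-(\psi-d)(n-\sqrt n)+o(1)\psi n\leq-4c_1\psi n$$
for some $c_1=c_1(d)>0$. The function $\Phi$ is $2\epsilon\sqrt n$-Lipschitz, and $\epsilon^2\leq\psi^2/(2\log q)$. Hence $\Phi\leq-2c_1\psi n$ with probability at least $1-q^{-cn}$. Take $\lambda=c_1d$. Since $\beta\psi\geq\log q$, we get $\E\min(1,K(A))\leq2q^{-cn}$. At most $2^{jd}C^n$ connected sets of size $n$ meet $B$, and class $j$ requires $n\geq2^j/(2d)$. Summation completes the proof.
\end{proof}

The factor $e^{\beta\lambda|\cC|}$ in \eqref{eq-product} allows us to detach a cluster from the boundary.

\begin{lemma}\label{lem-boundary}
As $L\to\infty$, $\ \E\max_\tau\mu^\tau_{\Lambda_{4L}}(\omega\text{ connects }\Lambda_{2L}\text{ to }\Lambda_{4L}^c)\to0$.
\end{lemma}

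\begin{proof}
Suppose that the connection occurs. For $3L\leq r\leq4L$, consider the components of $\omega\cap E(\Lambda_r)$ that contain a vertex of $\Lambda_{2L}$ connected in $\omega$ to $\Lambda_{4L}^c$. Let $V_r$ be their union. These sets are nonempty and increasing in $r$. So there is a first $r\in[3L,4L-1]$ such that
$$|V_{r+1}|\leq(1+\theta)|V_r|,\qquad\theta=C(\log L)/L.$$
Each open edge leaving $V_r$ ends in $V_{r+1}\setminus\Lambda_r$, and distinct such edges have distinct outer endpoints. There are thus at most $\theta|V_r|$ of them. Close them all.

The components of $V_r$ become interior clusters $\cC_1,\dots,\cC_m$ of diameter at least $L$. Each touches the inner boundary of $\Lambda_r$, so none lies in the hull of another. Their cells $A_1,\dots,A_m$ are therefore disjoint, and $|\partial A_i|\geq L$. The weight has been divided by at most $e^{\beta\theta|V_r|}$.

The new configuration and the family $\{A_i\}$ determine $V_r$. The original configuration is recovered by choosing at most $\theta|V_r|$ of the at most $2d|V_r|$ edges of $\partial V_r$, which can be done in at most $(2de/\theta)^{\theta|V_r|}$ ways. For large $L$, uniformly as $T\downarrow0$,
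$$e^{\beta\theta}(2de/\theta)^\theta\leq e^{\beta\lambda}.$$
Summing \eqref{eq-product} over nonempty families, the probability of the connection is at most $e^\Sigma-1$ for every $\tau$. Here $\Sigma$ is the sum of $K(A)$ over the possible cells $A\subset\Lambda_{4L}$ with $|\partial A|\geq L$. By Lemma~\ref{lem-K},
\[
\E\min(1,\Sigma)\leq CL^d\sum_{j:\,2^{j+1}>L}q^{-c2^{\gamma j}}\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm-sharp}(ii)}

Define
$$\pi=\max_{\tau,\tau'}\ \mu^\tau_{\Lambda_{4L}}\otimes\mu^{\tau'}_{\Lambda_{4L}}\big(\omega\cup\omega'\text{ connects }\Lambda_L\text{ to }\Lambda_{4L}^c\big).$$
We first show that $\E\pi\to0$ as $L\to\infty$. Choose maximizing boundary conditions as measurable functions of $h$. In either sample, let $\mathcal X_j$ consist of the $j$-cubes that meet a class $j$ cell of an interior cluster. By \eqref{eq-product}, separated cubes $B_1,\dots,B_m$ all belong to $\mathcal X_j$ with conditional probability at most $\prod_i\min(1,K_j(B_i))$. This bound does not involve the boundary condition. By independence and Lemma~\ref{lem-K}, we may apply Lemma~\ref{lem-sparse} with $\alpha=\gamma$.

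Suppose that neither sample connects $\Lambda_{2L}$ to $\Lambda_{4L}^c$. Take a self-avoiding path in $\omega\cup\omega'$ from $\Lambda_L$ to $\Lambda_{4L}^c$. Each of its first $L$ vertices lies in an interior cluster of one of the samples. By Lemma~\ref{lem-sparse}, such a path exists with averaged probability at most $2|\Lambda_L|\exp(-cL^{\gamma/(d+1)})$. Together with Lemma~\ref{lem-boundary}, this gives $\E\pi\to0$. Fix $L\geq2$ such that
$$3^d(\E\pi)^{10^{-d}}\leq e^{-1}.$$

Let $\pi_z$ be the analogue of $\pi$ for the box $Lz+\Lambda_{4L}$. Take independent samples on $\Lambda_N$ with arbitrary boundary conditions, where $N\geq8L$. By the exchange argument, the distance between the two laws of $\sigma_o$ is at most the probability that $\omega\cup\omega'$ connects $o$ to $\Lambda_N^c$.

Follow such a connection until it leaves $\Lambda_{N-6L}$, round its vertices to $L\Z^d$, and erase loops. This produces a self-avoiding $*$-path $z_0=o,z_1,\dots,z_M$ with $M=\lfloor N/L\rfloor-7$. For each $i$ we have $Lz_i+\Lambda_{4L+1}\subset\Lambda_N$, and the connection defining $\pi_{z_i}$ occurs. There are at most $3^{dM}$ such paths.

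From each path select at least $10^{-d}M$ points that are congruent modulo $10$. The corresponding boxes $Lz+\Lambda_{4L+1}$ are disjoint. Given the spins of both samples outside the selected boxes $Lz+\Lambda_{4L}$, the connections in these boxes are independent and have probabilities at most $\pi_z$. Therefore
$$m_N\leq\sum_{\text{paths}}\ \prod_{z\text{ selected}}\pi_z.$$
The factors in each product are independent under $\P$. Hence $\E m_N\leq3^{dM}(\E\pi)^{10^{-d}M}\leq e^{-M}$, which proves the theorem. \qed

\end{document}
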